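\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hPr}{\widehat{\mathrm{Pr}}}
\let\Im\relax
\let\Re\relax
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\m}{m}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Absolutely continuous spectrum implies ballistic transport\\
on all non-amenable unimodular graphs\\
for random potentials with a Cauchy component}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

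\begin{abstract}
We consider a quantum particle on a non-amenable Cayley graph, or any other
non-amenable unimodular transitive graph, in an i.i.d.\ potential which contains
an arbitrarily weak Cauchy component. At every strength of the disorder, all
absolutely continuous states move ballistically and no singular state does.
Furthermore the metallic phase is open, so that the typical local density of
states vanishes at every mobility edge. In place of the recursion available on
trees, the proof uses the relative entropy of the squared Green function with
respect to a classical resolvent.
\end{abstract}

\section{Introduction}

Aizenman and Warzel \cite{AW12} proved that for a random potential on a regular
tree, wave packets in the absolutely continuous ($ac$) spectrum spread
ballistically, whichever mechanism produced that spectrum. Their argument relies
on the recursion relation for the Green function, and is lost when the graph has
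loops. For a classical particle, however, a positive speed is caused by
non-amenability, and loops are irrelevant. We show that the same is true for
the quantum particle, provided the potential has a Cauchy component. No
assumption is made on the strength of the disorder, on the degree of the graph,
or on its hyperbolicity.

\subsection{Spectrum and dynamics on graphs of exponential growth}

Let $\G$ be a connected vertex-transitive graph of finite degree $D$, with
adjacency operator $A$, distance $d$, and a marked vertex $0$. We write
$|x|=d(0,x)$ and consider
\begin{equation}\label{eq:H}
 H=-A+V \qquad\text{on } \ell^2(\G),
\end{equation}
with Green function $G(x,y;\zeta)=\langle\delta_x,(H-\zeta)^{-1}\delta_y\rangle$.
The position at times of order $\eta^{-1}$ of a particle started in the state
$\psi$ is described by
\begin{equation}
 \hPr_{\psi,\eta}(|x|<R):=2\eta\int_0^\infty e^{-2\eta t}
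 \sum_{|x|<R}\big|(e^{-itH}\psi)(x)\big|^2\,dt .
\end{equation}
The following facts form the background of our result.

\begin{enumerate}
\item The motion is never faster than ballistic \cite[App.~B]{AW12}. The general
lower bounds which follow from continuity of the spectral measure \cite{Gu}
control only the \emph{volume} occupied by the wave packet. On a graph of
exponential growth they give a distance of order $\log t$.

\item Ballistic motion was proven at weak disorder on regular trees \cite{Kl},
Bethe strips \cite{KS} and universal covers of finite graphs \cite{BS}, and in
the whole $ac$ spectrum on regular trees \cite{AW12}. For regular trees there is
also a criterion for $ac$ spectrum \cite{AW13}, and at large degree a proof that
the phases are separated by finitely many mobility edges \cite{AL}.

\item On graphs which are not tree-like, $ac$ spectrum was established only
recently. Becker and Oltman \cite{BO} obtained it for bounded potentials on the
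hyperbolic square lattice and its products with $\mathbb Z^d$, and the preprint
\cite{OA3} treats $\mathbb Z^d$, $d\ge3$, at weak disorder. Both works leave the
rate of transport open.

\item In percolation theory the analogous questions are settled on all
non-amenable unimodular graphs. The random walk on an infinite Bernoulli cluster
has positive speed \cite{BLS}, and the percolating phase is open: there is no
infinite cluster at the critical point \cite{BLPS}.
\end{enumerate}

Our main result is a quantum counterpart of the last two statements.

\subsection{Statement of the main result}

We make two assumptions.
\begin{enumerate}
\item[A1.] $\G$ is non-amenable, that is $\Delta:=D-\|A\|>0$. It is also
unimodular, that is, the \emph{mass transport principle}
$\sum_yF(0,y)=\sum_yF(y,0)$ holds for all automorphism-invariant $F\ge0$.
\item[A2.] $V(x)=U(x)+\lambda\,\omega(x)$ with $\lambda>0$. The $U(x)$ are i.i.d.\
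with an arbitrary distribution. The $\omega(x)$ are i.i.d., independent of $U$,
with density $\pi^{-1}(1+v^2)^{-1}$.
\end{enumerate}
Condition A1 holds for every Cayley graph of every finitely generated
non-amenable group, for the regular tilings of the hyperbolic plane, and for the
products of these with $\mathbb Z^d$; see \cite{LP}. The case $U=0$ of A2 is
Lloyd's model \cite{Ll}.

For fixed $\G$ and fixed law of $U$ we define the \emph{metallic phase} by
\begin{equation}
 \M:=\big\{(E,\lambda)\,:\,\Im G(0,0;E+i\eta)\text{ does not tend to $0$ in
 probability as }\eta\downarrow0\big\},
\end{equation}
and put $\M_\lambda=\{E:(E,\lambda)\in\M\}$. The set $\M_\lambda$ agrees up to a
Lebesgue null set with the set $\sigma_{ac}(H)$ of \cite{AW12}, but its
definition makes sense at every energy.

\begin{theorem}\label{thm:main}
Under {\rm A1--2} the set $\M$ is open in $\R\times(0,\infty)$, and for every
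$\lambda>0$:
\begin{enumerate}
\item[(a)] Almost surely the spectrum of $H$ is purely absolutely continuous in
$\M_\lambda$ and purely singular in its complement.
\item[(b)] For any unit vector $\psi$ in the absolutely continuous subspace of
$H$, depending measurably on $V$,
\begin{equation}\label{eq:main}
 \lim_{b\downarrow0}\ \limsup_{\eta\downarrow0}\
 \E\big[\hPr_{\psi,\eta}(|x|<b\,\eta^{-1})\big]=0 .
\end{equation}
\item[(c)] For any such vector in the singular subspace, and every $b>0$, the
expectation in \eqref{eq:main} tends to $1$ as $\eta\downarrow0$.
\end{enumerate}
\end{theorem}

Some remarks on the statement and on the sources of the method:

\begin{enumerate}
\item Since $\M$ is open, $\Im G(0,0;E+i\eta)\to0$ in probability at \emph{every}
point of its boundary. In this sense the Anderson transition is continuous.
Also, $\sigma_{ac}(H)$ is up to a null set a countable union of open intervals,
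which is a part of the picture suggested in \cite[App.~A]{AW12}.

\item The proof characterizes $\M$ by a strict inequality,
\eqref{eq:crit} below, for the Green function at one positive distance from the
real axis. In Appendix~\ref{app:ex} it is verified for some non-hyperbolic graphs.

\item The Cauchy component is essential to the proof. Bounded and Gaussian
potentials are not covered, nor are those of \cite{AW12}, which have finite
moments. In contrast to \cite{AW12}, we obtain no rate in $b$.

\item That a Cauchy average amounts to an imaginary potential is Lloyd's
observation \cite{Ll}. The Ward identity is used in \cite{OA2,OA3} to view
$|G|^2$ as an electrical network while the absorption is gradually removed, and
\cite{OA2} shows that a Cauchy replacement does not increase the mean Dirichlet
energy. Sabot \cite{Sa} studies $|G|^2$ along a Brownian interpolation of the
Cauchy potential and relates it heuristically to the $\mathbb H^{2|2}$ model. The
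flow in Section~\ref{sec:flow} is a variant of these constructions. What is added
here are Theorems~\ref{thm:ent} and~\ref{thm:N}, which yield \emph{lower} bounds
on transport without a small parameter. Their proofs borrow from Yau's relative
entropy method \cite{Ya}, from a semigroup formula of Ivanisvili, van Handel and
Volberg \cite{IHV}, and from the barrier method of \cite{BSS,RR}.
\end{enumerate}

\section{Proof of ballistic transport on non-amenable graphs}

\subsection{The squared Green function as a classical resolvent}\label{sec:flow}

\paragraph{Conventions.}
All random fields $t(x)$ and kernels $k(x,y)$ below are \emph{covariant}: they
are functions of i.i.d.\ variables attached to the sites, in a way which commutes
with the automorphisms of $\G$. Fields are identified with multiplication
operators, and $\E t$ means $\E t(0)$. We put
\[
 \m(k):=\E\sum_yk(0,y),\qquad \|k\|_1:=\m(|k|),\qquad
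 \nu(x,y):=\tfrac12(2D)^{-d(x,y)} .
\]
Mass transport reads $\m(k)=\m(k^T)$, and $\sum_y\nu(x,y)\le1$. For kernels,
juxtaposition is the operator product, while inequalities, quotients, logarithms
and products marked by a dot are entrywise. The symbol $\|k\|$ denotes the
essential supremum of the operator norm. Non-amenability enters through the two
inequalities
\begin{equation}\label{eq:poinc}
 \Delta\|f\|^2\le\sum_{\{x,w\}\text{ edge}}|f(x)-f(w)|^2,\qquad
 2\Delta\Var t(0)\le\sum_{w\sim0}\E|t(w)-t(0)|^2
\end{equation}
for $f\in\ell^2(\G)$ and bounded fields $t$. The first is A1. The second is known
\cite{LN}, and its proof is recalled in Appendix~\ref{app:local}.

\paragraph{The flow.}
Let $Y_x(\cdot)$, $x\in\G$, be independent standard Cauchy processes, independent
of $U$. For $E\in\R$ and $0<\gamma\le\mu/2$ let
\begin{equation}
 G_\gamma:=\big(-A+U+Y(\mu-\gamma)-E-i\gamma\big)^{-1},
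\end{equation}
and let $\F_\gamma$ be generated by $U$ and by $Y$ up to time $\mu-\gamma$. For
$\mu=\lambda+\eta$ and $\gamma=\eta$ this is the Green function of $H$ at
$E+i\eta$. Omitting the index $\gamma$ when it is clear, we write
\[
 Q:=|G|^2,\qquad \rho(x):=\Im G(x,x),\qquad c:=\gamma Q,\qquad P:=\rho^{-1}c ,
\]
where $|G|^2$ is entrywise. The kernel $c$ is symmetric, and $P$ is stochastic by
the Ward identity $\sum_yc(x,y)=\rho(x)$.

If $F$ is bounded and holomorphic in the closed lower half plane, then
$\E F(v+Y_0(h))=F(v-ih)$. Hence $G_\gamma$ is a martingale as $\gamma$ decreases.
(Here and below one applies the formula in finite volume and then uses strong
resolvent convergence.) In particular
\[
 \bar\rho:=\E\rho=\E\Im(-A+U-E-i\mu)^{-1}(0,0)\in(0,1/\mu]
\]
is independent of $\gamma$ and continuous in $(E,\mu)$. The potential at each site
has a density bounded by $2/(\pi\mu)$. We shall use the standard bounds
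\begin{equation}\label{eq:apriori}
 \E|G(x,y)|^{1/2}\le C,\qquad
 \sum_ye^{2a|y|}Q(0,y)\le\frac4{\gamma^2},\qquad
 \sum_y|y|^2c(0,y)\le\frac{D^2}{\gamma^2}\rho(0),
\end{equation}
which hold also on subgraphs. The first is the a priori bound of \cite{AM}, with
$C$ depending only on the bound on the densities. The second is the
Combes--Thomas estimate, with $D(e^a-1)=\gamma/2$. The third follows from
$|y|G\delta_0=G\,[\,|y|,A]\,G\delta_0$.

\paragraph{Dependence on one site.}
Let $v$ be the potential at $z$, and $G^{(z)}$ the Green function of
$\G\setminus\{z\}$, extended by zero. Then
\begin{equation}\label{eq:schur}
 G(x,y)=G^{(z)}(x,y)+\frac{u_z(x)u_z(y)}{v-\Sigma_z},\qquad
 \Im\Sigma_z=\gamma\|u_z\|^2 ,
\end{equation}
where $u_z=\delta_z+G^{(z)}A\delta_z$ and
$\Sigma_z=E+i\gamma+\langle A\delta_z,G^{(z)}A\delta_z\rangle$. Thus
$P(z,x)=|u_z(x)|^2/\|u_z\|^2$ does not depend on $v$. The map
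$v\mapsto e:=(v-\overline{\Sigma}_z)/(v-\Sigma_z)$ sends the measure
$\pi^{-1}\rho(z)\,dv$ to the uniform distribution on the unit circle. If primes
refer to another value $v'$ of the potential at $z$, then
\begin{equation}\label{eq:jump}
 G'(x,y)-G(x,y)=\frac{e'-e}{2i\gamma}\,\frac{u_z(x)u_z(y)}{\|u_z\|^2},\qquad
 |e'-e|^2=4(v'-v)^2\rho(z)\rho'(z),
\end{equation}
and therefore
\begin{equation}\label{eq:qv}
 \int\frac{|G'(x,y)-G(x,y)|^2}{\pi(v'-v)^2}\,dv'
 =\frac{\rho(z)}{\gamma^2}P(z,x)P(z,y)=\frac{Q(x,z)Q(z,y)}{\rho(z)} .
\end{equation}
A version for finite steps $0<h<\gamma$ is
\begin{equation}\label{eq:bessel}
 \E\big[\,|G_{\gamma-h}(x,y)-G_\gamma(x,y)|^2\,\big|\,\F_\gamma\big]\ \ge\
 h\sum_z\frac{|G_\gamma(x,z)|^2|G_\gamma(z,y)|^2}{\Im G_\gamma(z,z)} .
\end{equation}
Indeed, given $\F_\gamma$ and the increment $\xi_z$ of $Y_z$, the mean of
$G_{\gamma-h}$ is \eqref{eq:schur} with $v$ replaced by $v+\xi_z+ih$. The variance
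of $(v+\xi_z+ih-\Sigma_z)^{-1}$ is $h|v-\Sigma_z|^{-2}/(\Im\Sigma_z-h)$, and
\eqref{eq:bessel} follows from Bessel's inequality. For $h=\beta\gamma$ it gives
\begin{equation}\label{eq:step}
 \E[c_{(1-\beta)\gamma}\,|\,\F_\gamma]\ \ge\ (1-\beta)
 \big(c_\gamma+\beta\,c_\gamma\rho_\gamma^{-1}c_\gamma\big).
\end{equation}

\paragraph{The two main estimates.}
By \eqref{eq:qv}, up to a martingale term $Q$ solves
$-\partial_\gamma Q=Q\rho^{-1}Q$. This is the resolvent equation for
$\rho(\gamma-L)^{-1}$, with $L$ the generator of a classical walk which is
reversible with respect to $\rho$. The martingale term, which describes
interference, is not small. Our first estimate says that its cost in relative
entropy is nevertheless summable over all scales.

\begin{theorem}\label{thm:ent}
Let $\gamma_0\le\mu/2$. Let the field $r$ and the kernel $k$ be
$\F_{\gamma_0}$-measurable, with $\|k\|\le1$, $k\ge\nu/R$ and $R^{-1}\le r\le R$
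for some constant $R$. For $0<\gamma\le\gamma_0$ define
\begin{equation}\label{eq:defS}
 \hat c_\gamma:=\gamma\,r^{1/2}k\,\big(\gamma_0-(\gamma_0-\gamma)k\big)^{-1}r^{1/2},
 \qquad S(\gamma):=\m\Big(c_\gamma\cdot\log\frac{c_\gamma}{\hat c_\gamma}\Big).
\end{equation}
Then $\hat c_\gamma>0$, $\|\hat c_\gamma\|\le R$, and
\begin{equation}\label{eq:ent}
 \gamma\,S(\gamma)\ \le\ \gamma_0\Big(S(\gamma_0)+\frac{34}{\mu}+\E r\Big).
\end{equation}
\end{theorem}

If the right side is negative, the entropy of $c_\gamma(0,\cdot)$ grows like
$\gamma^{-1}$, which requires ballistic motion. To make it negative we need
$c_{\gamma_0}$ to have a small operator norm away from rare traps. This is
measured, for real kernels with $\|k\|_1<\infty$, by
\begin{equation}
 N(k):=\inf\big\{\E\alpha+\E\alpha'\ :\
 |\langle f,kg\rangle|\le\langle f,\alpha f\rangle+\langle g,\alpha'g\rangle
 \text{ for all }f,g\big\},
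\end{equation}
where $\alpha,\alpha'\ge0$ are fields and $f,g$ are real and finitely supported.

\begin{theorem}\label{thm:N}
If $(E,\mu)\in\M$, then $\lim_{\gamma\downarrow0}N(c_\gamma)=0$.
\end{theorem}

We first deduce Theorem~\ref{thm:main} from these two statements, then prove
Theorem~\ref{thm:ent}, and finally the more involved Theorem~\ref{thm:N}.

\subsection{Conditional proof of the main result}

Two local estimates are needed. Both are proven in Appendix~\ref{app:local}. Call
a family of parameters $(E,\mu,\gamma)$ \emph{metallic} if $(E,\mu)$ stays in a
compact subset of $\R\times(0,\infty)$ and, for some $a>0$, one has
$\PP(\rho(0)>a)\ge a$ throughout the family. Define the overlap
\[
 O(x,w):=\sum_y\min\{c(x,y),c(w,y)\}\ \le\ \min\{\rho(x),\rho(w)\}.
\]

\begin{lemma}\label{lem:reg}
Uniformly over any metallic family, and for $w\sim0$,
\[
 \lim_{\kappa\downarrow0}\PP\big(O(0,w)<\kappa\big)=0,\qquad
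 \lim_{K\to\infty}\E\big[\rho(0);\,|G(0,0)|>K\big]=0 .
\]
In particular $1/\rho(0)$ is tight and $\rho(0)$ is uniformly integrable.
\end{lemma}

\begin{lemma}\label{lem:min}
For all $a>0$ one has
$\ \gamma\m(c\cdot d)\le Da+2D\mu^{-1}\,\PP(\rho(0)>a)^{1/2}$.
\end{lemma}

\begin{proof}[Conditional proof of Theorem~\ref{thm:main}]
\emph{1. A criterion at one scale.} Let $(E,\mu)=(E_0,\lambda_0)\in\M$ and
$\eps>0$. By Theorem~\ref{thm:N} there are $\gamma_0<\mu/2$ and a field
$\ell\ge\eps$ with $\E\ell\le2\eps$ and
$\|\ell^{-1/2}c_{\gamma_0}\ell^{-1/2}\|\le1$. Taking a conditional expectation, we
may assume that $\ell$ depends only on $U$ and $Y(\mu-\gamma_0)$. In
Theorem~\ref{thm:ent} choose
\[
 k=\tfrac12\,\ell^{-1/2}c_{\gamma_0}\ell^{-1/2}+\tfrac12\,\nu,\qquad
 r=1+\rho_{\gamma_0}.
\]
By mass transport and Jensen's inequality,
$S(\gamma_0)\le\E[\rho\log(2\ell/r)]\le\bar\rho\log(4\eps/\bar\rho)$. For small
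$\eps$ we thus have
\begin{equation}\label{eq:crit}
 S(\gamma_0)+\frac{34}\mu+\E r\ <\ 0 .
\end{equation}

\emph{2. Openness.} Write $Y(\mu-\gamma_0)=(\mu-\gamma_0)\,\omega$, and keep $k$
and $r$ fixed as functions of $(U,\omega)$ while $(E,\mu)$ varies. Since
$|\log\hat c_{\gamma_0}|\le C(1+d)$, strong resolvent continuity and the
Combes--Thomas bound show that $S(\gamma_0)$ is continuous in $(E,\mu)$. So by
Theorem~\ref{thm:ent} there are $v_0>0$ and an open neighborhood $\mathcal O$ of
$(E_0,\lambda_0)$ on which
\begin{equation}\label{eq:gain}
 -S(\gamma)\ge v_0/\gamma\qquad\text{for all }\gamma\le\gamma_0 .
\end{equation}
For any kernel $0\le j\le c$, the bounds $\hat c\le R$ and
$j\cdot\log(\nu/j)\le\nu$ give
\begin{equation}\label{eq:gibbs}
 \m\big(j\cdot\log(\hat c/j)\big)\le C+C\m(j\cdot d),
\end{equation}
with $C$ independent of $\gamma$. Taking $j=c$, we see that $\gamma\m(c\cdot d)$
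is bounded away from zero for $(E,\mu)\in\mathcal O$ and small $\gamma$. By
Lemma~\ref{lem:min} this family is metallic. The choice $\mu=\lambda+\eta$,
$\gamma=\eta$ now shows that $\mathcal O\subset\M$.

\emph{3. Spectral type.} For almost every $E\notin\M_\lambda$ the boundary value
$\Im G(0,0;E+i0)$ vanishes almost surely, so there is no $ac$ spectrum there. For
almost every $E\in\M_\lambda$, Step 2 and Lemma~\ref{lem:reg} give
$\E\Im G(0,0;E+i0)=\bar\rho(E,\lambda)$. The averaged spectral measure of
$\delta_0$ is $\pi^{-1}\bar\rho(E,\lambda)\,dE$, so on $\M_\lambda$ it is
exhausted by the $ac$ part. The same holds at every site, which proves (a).

\emph{4. Dynamics.} By \cite[Lemma II.1]{AW12}, which holds on any graph when the
averaged spectral measure has a bounded density, for $f\in L^2(\R)$ and uniformly
in $L$,
\[
 \E\big[\hPr_{f(H)\delta_0,\eta}(|x|<L)\big]
 =\frac1\pi\int|f(E)|^2\;\eta\sum_{|x|<L}\E|G(0,x;E+i\eta)|^2\,dE+o(1)
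\]
as $\eta\downarrow0$, and likewise for $|x|\ge L$. The factor multiplying
$|f(E)|^2$ is at most $1/\lambda$. For $f$ supported in $\M_\lambda$,
\eqref{eq:main} for $\psi=f(H)\delta_0$ follows from Lemma~\ref{lem:one} below and
Fatou's lemma. For $E\notin\M_\lambda$, Lemma~\ref{lem:min} and Markov's
inequality show that $\eta\sum_{|x|\ge b/\eta}\E|G(0,x;E+i\eta)|^2\to0$. Hence
$\E[\hPr_{f(H)\delta_0,\eta}(|x|\ge b/\eta)]\to0$ if $f$ vanishes on $\M_\lambda$.
By covariance, $\delta_0$ may be replaced by any $\delta_x$.

Finally, $\hPr_{\psi,\eta}(\cdot)^{1/2}$ is a seminorm in $\psi$ which is bounded
by $\|\psi\|$. By (a), a vector as in (b) or (c) is the limit of
$\sum_{|x|\le n}\psi(x)f_n(H)\delta_x$, with $f_n$ the indicator of
$[-n,n]\cap\M_\lambda$ or of $[-n,n]\setminus\M_\lambda$, respectively. This
proves (b) and (c).
\end{proof}

The bound \eqref{eq:gain} says only that a positive fraction of the wave is fast.
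The next lemma shows that all of it is.

\begin{lemma}\label{lem:one}
If $(E,\lambda)\in\M$, then
$\displaystyle\lim_{b\downarrow0}\limsup_{\eta\downarrow0}\,
\eta\sum_{|x|<b/\eta}\E|G(0,x;E+i\eta)|^2=0$.
\end{lemma}

\begin{proof}
We use Steps 1 and 2 at $(E,\lambda)$, and take $(\mu,\gamma)$ close to
$(\lambda,0)$. Define
\[
 F_b(\mu,\gamma):=\sup\{\m(j):\ 0\le j\le c_\gamma,\ \|j\|\le e^{-b/\gamma}\},
 \qquad
 F:=\sup_{b>0}\ \liminf_{\mu\to\lambda,\,\gamma\downarrow0}F_b(\mu,\gamma).
\]
One may restrict to symmetric, $\F_\gamma$-measurable $j$. The entries of $j$ are
at most $e^{-b/\gamma}$, and a ball of radius $n$ has at most $(D+1)^n$ sites. It
therefore suffices to prove $F=\bar\rho(E,\lambda)$.

First, $F>0$. The kernel $j=c\cdot\one[c\le e^{-b/\gamma}\hat c/R]$ is admissible,
and \eqref{eq:gain}, \eqref{eq:gibbs} and the last bound in \eqref{eq:apriori} give
\[
 v_0/\gamma\ \le\ \bar\rho\,(b/\gamma+\log R)+C+C\gamma^{-1}\m(j)^{1/2}.
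\]

Suppose now that $F<\bar\rho(E,\lambda)$. Let $0\le j\le c_\gamma$ be symmetric
and $\F_\gamma$-measurable, with $F/2\le\m(j)\le F$. We shall increase its mass by
a fixed amount, at the price of a power of $\gamma$ in the norm.

\emph{Smoothing.} Put $t(x):=\rho(x)^{-1}\sum_yj(x,y)$ and
$j_1:=\min\{c,(1+A)j\}\ge j$. We claim that for some $\theta_1>0$, independent of
$j$, $\mu$ and $\gamma$,
\begin{equation}\label{eq:alt}
 \E[\rho\,t(1-t)]\ge\theta_1\qquad\text{or}\qquad\m(j_1)\ge\m(j)+\theta_1 .
\end{equation}
By uniform integrability of $\rho$, both $\E t$ and $\E(1-t)$ are bounded away
from zero. If $\E[\rho\,t(1-t)]$ is small, then by tightness of $1/\rho$ the field
$t$ is close in $L^1$ to $\one[t>1/2]$. The variance of this indicator is then
bounded away from zero. By \eqref{eq:poinc} and mass transport, so is the
probability of $\Omega=\{t(w)>\frac12\ge t(0)\}$ for some $w\sim0$. Now
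\[
 \sum_y\,(j_1-j)(0,y)\ \ge\ O(0,w)-\rho(w)(1-t(w))-\rho(0)t(0),
\]
so that $\m(j_1)-\m(j)\ge\E[O(0,w);\Omega]-4\,\E[\rho\,t(1-t)]$. With
Lemma~\ref{lem:reg} this proves \eqref{eq:alt}. If the second alternative holds,
replace $j$ by $\frac12(j_1+j_1^T)$ and redefine $t$ accordingly.

\emph{One step of the flow.} Let $0<\beta\le\frac12$, $\gamma'=(1-\beta)\gamma$,
$\bar c=\E[c_{\gamma'}|\F_\gamma]$ and $\chi=\one[\rho\ge\gamma]$. By
\eqref{eq:step},
\[
 j':=(1-\beta)\big(j+\beta\,j\chi\rho^{-1}c+\beta\,(c-j)\chi\rho^{-1}j\big)\ \le\ \bar c .
\]
Since $\|c\|\le1/\gamma$, we have $\|j'\|\le C\gamma^{-2}\|j\|$. By mass transport,
\[
 \m(j')\ \ge\ (1-\beta^2)\m(j)+\tfrac\beta2\,\E[\rho\,t(1-t)]-\gamma .
\]
Fix $\beta$ small in terms of $\theta_1$ and $\lambda$. In either case of
\eqref{eq:alt}, $\m(j')$ then exceeds the original mass by a constant
$\theta\in(0,F)$.

\emph{Removing the conditional expectation.} Apply Theorem~\ref{thm:ent} from the
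initial scale $\gamma$, with $r=1+\rho_\gamma$ and
$k=r^{-1/2}(c_\gamma+\nu)r^{-1/2}$. The symmetric kernel $k$ maps the function
$r^{1/2}$ to a smaller one. Hence $\|k\|\le1$ and
$\m(\hat c_{\gamma'})\le\E r$. For this choice $S(\gamma)\le0$, and so
$S(\gamma')\le C$. As $\hat c_{\gamma'}$ is $\F_\gamma$-measurable,
\[
 \m\Big(c_{\gamma'}\cdot\log_+\frac{c_{\gamma'}}{\bar c}\Big)
 \le\m\Big(c_{\gamma'}\cdot\log_+\frac{c_{\gamma'}}{\hat c_{\gamma'}}\Big)
 +\m\Big(c_{\gamma'}\cdot\frac{\hat c_{\gamma'}}{\bar c}\Big)
 \le S(\gamma')+2\m(\hat c_{\gamma'})\le C .
\]
The kernel
$j'':=(j'/\bar c)\cdot c_{\gamma'}\cdot\one[c_{\gamma'}\le\bar c/\gamma]$ therefore
satisfies
\[
 0\le j''\le c_{\gamma'},\qquad \|j''\|\le\|j'\|/\gamma,\qquad
 \m(j'')\ge\m(j')-C/\log(1/\gamma).
\]

Choose $b$ with $\liminf F_b>F-\theta/2$, and start from an admissible $j$, scaled
to have mass $F-\theta/2$. The three steps give
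$\liminf F_{b/4}\ge F+\theta/2$, which contradicts the definition of $F$.
\end{proof}

\subsection{The entropy cost of interference}

\begin{proof}[Proof of Theorem~\ref{thm:ent}]
Let $q=\hat c_\gamma/\gamma$. The Neumann series shows that $\|q\|\le R/\gamma$ and
$q\ge\nu/(R^2\gamma_0)$. Differentiation gives $-\partial_\gamma q=q\,r^{-1}q$. Put
$h:=Q\cdot\log(Q/q)$, so that $S=\gamma\m(h)$.

Fix $y$. For the moment replace $G_\gamma$ by the Green function of a finite ball
$\Lambda\ni0,y$, leaving $q$ unchanged. Then $G(0,y)$ is a nonzero rational
function of the potential, so $Q(0,y)>0$ almost surely. The generator of the flow,
\[
 -\partial_\gamma+\sum_{z\in\Lambda}\mathrm{p.v.}\!\!\int
 \frac{(\,\cdot\,)'-(\,\cdot\,)}{\pi(v'-v)^2}\,dv' ,
\]
annihilates $G(0,y)$. Conditionally on $\F_{\gamma_0}$, Dynkin's formula applies
to $h(0,y)$, which is bounded with bounded H\"older continuous first derivatives.
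Let $\Psi(s',s)=s'\log(s'/s)-s'+s$. Under a jump,
\[
 h'-h=\Psi(Q',Q)+\Big(1+\log\frac Qq\Big)
 \Big(|G'-G|^2+2\Re\big[\overline G\,(G'-G)\big]\Big),
\]
where all kernels are evaluated at $(0,y)$. Together with \eqref{eq:qv} this gives
\begin{equation}\label{eq:dynkin}
 -\frac{d}{d\gamma}\E\,h(0,y)=\E\sum_{z}\int\frac{\Psi(Q',Q)}{\pi(v'-v)^2}\,dv'
 +\E\Big[B\Big(1+\log\frac Qq\Big)-\frac Qq\,\hat B\Big],
\end{equation}
with $B=(Q\rho^{-1}Q)(0,y)$ and $\hat B=(q\,r^{-1}q)(0,y)$.

\emph{The first term.} For $s>0$,
\[
 \Psi(s^2,1)\le(s-1)^2(5+8\log_+s).
\]
For $s\le2$ this follows from $\log s\le s-1$, and for $s\ge2$ from
$\Psi(s^2,1)\le2s^2\log s$. By \eqref{eq:jump}, $G(0,y)$ is either independent of
$v$ or proportional to $e-w$, where $w\in\mathbb C$ and the factor of
proportionality do not depend on $v$. In the latter case
\[
 \Psi(Q',Q)\le|G'-G|^2\Big(5+8\log\Big(1+\frac2{|e-w|}\Big)\Big).
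\]
The mean of $\log(1+2/|e-w|)$ over the unit circle is at most
$\log(3+|w|)-\log_+|w|\le\log4$. Integrate first over $v'$ using \eqref{eq:qv}, and
then over $v$, whose density is at most $2/(\pi\mu)$. The second integration is
legitimate because this term does not involve $q$. Since $5+8\log4<17$, the first
term of \eqref{eq:dynkin} is at most
\[
 \frac{34}{\mu\gamma^2}\,\E\sum_zP(z,0)P(z,y).
\]

\emph{The second term.} The inequality $\log s\le s-1$ at $s=Q\hat B/(qB)$ bounds
the bracket by $B\log(B/\hat B)$. By the log-sum inequality, that is at most
\[
 \sum_z\frac{Q(0,z)Q(z,y)}{\rho(z)}
 \Big(\log\frac{Q(0,z)}{q(0,z)}+\log\frac{Q(z,y)}{q(z,y)}+\log\frac{r(z)}{\rho(z)}\Big).
\]
Using $\rho\log(r/\rho)\le r$, we arrive at
\begin{equation}\label{eq:diffineq}
 -\frac d{d\gamma}\E\,h(0,y)\le\E\sum_z\Big[\frac{h(0,z)P(z,y)+P(z,0)h(z,y)}\gamma
 +\frac{34/\mu+r(z)}{\gamma^2}P(z,0)P(z,y)\Big].
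\end{equation}

Integrate \eqref{eq:diffineq} over $[\gamma,\gamma_0]$ and let $\Lambda\uparrow\G$.
To justify the limit, note that $u_z(x)=(v-\Sigma_z)G(z,x)$ and
$|\Sigma_z-E-i\gamma|\le D/\gamma$. The equation for the Green function then gives
\[
 P(z,x)^{1/2}\le|u_z(x)|\le\delta_{zx}+\sum_{w\sim z}|G(w,x)|+\frac D\gamma|G(z,x)| .
\]
By \eqref{eq:apriori}, $\sum_ze^{2ad(z,x)}P(z,x)\le C_\gamma$. Moreover
$|h|\le C_\gamma(1+d)\cdot Q+\nu$. These bounds are uniform in $\Lambda$ and in the
potential. They permit the passage to the limit, and then the summation over $y$.
By mass transport,
\[
 \m(h_\gamma)\le\m(h_{\gamma_0})+\int_\gamma^{\gamma_0}
 \Big(\frac2s\m(h_s)+\frac{34/\mu+\E r}{s^2}\Big)ds .
\]
Gronwall's inequality yields
$\gamma^2\m(h_\gamma)\le\gamma_0^2\m(h_{\gamma_0})+(\gamma_0-\gamma)(34/\mu+\E r)$,
and hence \eqref{eq:ent}.
\end{proof}

\subsection{Vanishing of the operator norm away from traps}

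In this part $(E,\mu)\in\M$ is fixed and $\gamma\downarrow0$. We show that
interference is negligible in the seminorm $N$, so that over any fixed number of
scales $c_\gamma$ follows the classical equation. The spectral gap of $\G$ then
drives $N(c_\gamma)$ to zero.

Clearly $N$ is a seminorm. It also satisfies
\begin{equation}\label{eq:Nprop}
 N(k)\le\|k\|_1,\qquad N(\E[k|\F])\le N(k),\qquad
 N(k\Pi)\le N(k),\qquad N(\Pi^Tk)\le N(k),
\end{equation}
for every automorphism-invariant $\sigma$-algebra $\F$ and every stochastic kernel
$\Pi$. The first bound comes from $|f(x)g(y)|\le\frac12(f(x)^2+g(y)^2)$. For the
second, take conditional expectations of $\alpha$ and $\alpha'$. For the last two,
use $(\Pi g)^2\le\Pi(g^2)$ and mass transport. The second bound also shows that
$N(k)$ is unchanged when auxiliary randomness is added.

\begin{lemma}\label{lem:diffuse}
The family $\{(E,\mu,\gamma):\gamma\le\mu/2\}$ is metallic, $\rho_\gamma(0)$
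converges in $L^1$, and for every $\delta>0$
\begin{equation}\label{eq:diffuse}
 \lim_{\gamma\downarrow0}\m\big(c\cdot\one[P>\delta\gamma]\big)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $g=G_\gamma(0,0)$. The variable $(g-i)/(g+i)$ is bounded and holomorphic in
the potential, hence a martingale. So the mean of
\[
 T:=1-\Big|\frac{g-i}{g+i}\Big|^2=\frac{4\rho(0)}{|g+i|^2}
\]
is nondecreasing in $\gamma$. Use this with $\mu+\eta$ in place of $\mu$, between
the scales $\eta$ and $\gamma$. By the definition of $\M$ and the tightness of $g$,
the mean at scale $\eta$ has a positive $\limsup$ as $\eta\downarrow0$. By
continuity in $\mu$ at fixed $\gamma$, it follows that $\inf_\gamma\E T>0$. As
$T\le\min\{1,4\rho(0)\}$, the family is metallic. By Lemma~\ref{lem:reg} the
martingale $\rho_\gamma(0)$ converges in $L^1$.

Let $\tilde G_\gamma$ be the Green function with an additional potential $-i$ at
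the origin. Then
\[
 \tilde G(0,z)=\frac{G(0,z)}{1-ig},\qquad
 \tilde G(z,z)=G(z,z)+\frac{i\,G(0,z)^2}{1-ig},\qquad |1-ig|\ge1 .
\]
The martingale $\tilde G_\gamma(0,0)$ is bounded by $1$, so it converges in $L^2$.
The proof of \eqref{eq:bessel} applies to $\tilde G$, and with $h=\gamma/2$ we get
\[
 \E\sum_z\frac{c(0,z)}{|1-ig|^4}\ \frac{Q(0,z)}{\rho(z)+Q(0,z)}\ \longrightarrow\ 0 .
\]
If $P(0,z)>\delta\gamma$, then $Q(0,z)>\delta\rho(0)$. In that case the factor
multiplying $c(0,z)$ is bounded below in terms of $K$ and $\delta$, unless $|g|>K$,
$\rho(z)>K$ or $\rho(0)<1/K$. By mass transport these exceptions carry a $c$-mass
of at most $2\E[\rho(0);|g|>K]+1/K$. Lemma~\ref{lem:reg} completes the proof.
\end{proof}

\begin{lemma}\label{lem:noise}
If $0<h\le\gamma\to0$, then $N\big(c_\gamma-\E[c_\gamma|\F_{\gamma+h}]\big)\to0$.
\end{lemma}

\begin{proof}
\emph{1. Reduction to random signs.} Given $\F_{\gamma+h}$, the kernel
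$c=c_\gamma$ is a function of the i.i.d.\ Cauchy increments $\xi_z$ of width $h$.
Let $\xi'$ be an independent copy of $\xi$. Denote by $M_z$, $\partial_zG$ and
$e'-e$ the changes of $c$, $G$ and $e$ when $\xi_z$ alone is replaced by $\xi'_z$,
and put $a_z=|e'-e|\le2$.

With $v_1=v-\xi_z$, the variance of $e$ with respect to $\xi_z$ equals
$4h\Im\Sigma_z/|v_1-ih-\Sigma_z|^2$. If $\E_z$ denotes the average over the
variables at $z$, it follows that
\begin{equation}\label{eq:a}
 \E_z\,a_z^2\le8\gamma\,\E_z\,\rho(z).
\end{equation}
For covariant weights $\vartheta_z(x,y)\in[0,1]$, \eqref{eq:jump} and mass
transport give
\[
 \Theta(\vartheta):=\gamma\m\Big(\sum_z\vartheta_z\cdot|\partial_zG|^2\Big)
 =\frac1{4\gamma}\,\E\Big[a_0^2\sum_{x,y}\vartheta_0(x,y)P(0,x)P(0,y)\Big]\le2\bar\rho .
\]
Since $|M_z|\le2\gamma|G|\cdot|\partial_zG|+\gamma|\partial_zG|^2$, the
Cauchy--Schwarz inequality yields
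\begin{equation}\label{eq:l1}
 \E\sum_y\Big(\sum_z\vartheta_z(0,y)M_z(0,y)^2\Big)^{1/2}
 \le\big(2\sqrt{\bar\rho}+\sqrt{\Theta(1)}\big)\sqrt{\Theta(\vartheta)}
 \le4\sqrt{\bar\rho\,\Theta(\vartheta)} .
\end{equation}

Let $\chi_z$ be independent Bernoulli variables of mean $p$. Let $\xi^p_z$ equal
$\xi_z'$ if $\chi_z=1$, and $\xi_z$ otherwise. Expectations in this paragraph are
conditional on $\F_{\gamma+h}$. Put
$Z_p=\sum_z(\chi_zM_z-\E[\chi_zM_z|\xi])$. If $c=\sum_Ic_I$ is the Hoeffding
decomposition in $\xi$, indexed by finite $I\subset\G$, then
\begin{equation}\label{eq:ihv}
 \E[Z_p\,|\,\xi^p]=p(2-p)\sum_I|I|\,(1-p)^{|I|-1}c_I(\xi^p).
\end{equation}
This is a product-space version of a formula in \cite{IHV}. For a product
$\prod_{z\in I}f_z(\xi_z)$ of centered functions it follows from
\[
 \E[f_z(\xi_z)|\xi^p]=(1-p)f_z(\xi_z^p),\quad
 \E[\chi_zf_z(\xi'_z)|\xi^p]=pf_z(\xi_z^p),\quad
 \E[\chi_zf_z(\xi_z)|\xi^p]=0 .
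\]
It extends to each entry of $c$ by continuity, because
$2\sum_I|I|\,\E c_I^2=\sum_z\E M_z^2\le4\sum_z\E|\partial_zG|^2<\infty$.

Note that $\int_0^1|I|(1-p)^{|I|-1}dp=1$ for $I\ne\emptyset$, and that $\xi^p$ has
the law of $\xi$. The terms of $Z_p$ are independent given $\xi$, so they can be
symmetrized with independent signs $\sigma_z$. By \eqref{eq:Nprop},
\[
 N\big(c-\E[c|\F_{\gamma+h}]\big)\le\int_0^1N(Z_p)\,\frac{dp}p
 \le2\int_0^1N\Big(\sum_z\sigma_z\chi_zM_z\Big)\frac{dp}p .
\]
By \eqref{eq:l1} the last seminorm is at most $6\bar\rho\sqrt p$. It remains to
show that it tends to zero for each $p$.

\emph{2. Truncation.} We have
$M_z=\gamma\Re[\overline{(2G+\partial_zG)}\cdot\partial_zG]$, and the operator
$2G+\partial_zG$ has norm at most $2/\gamma$. So by \eqref{eq:jump},
\begin{equation}\label{eq:form}
 |\langle f,M_zf\rangle|\le\frac{a_z}\gamma\sum_xP(z,x)f(x)^2 .
\end{equation}
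Fix $\eps\in(0,1]$ and $\delta=\eps^6/2000$. Let $\one_z$ be the indicator of
$\{x:P(z,x)\le\delta\gamma\}$, and put
\[
 M_z^\circ:=\chi_z\one[a_z\ge\gamma]\ \one_zM_z\one_z .
\]
Recall that $P(0,\cdot)$ does not depend on the variables at $0$. By \eqref{eq:a},
the entries discarded in passing from $\chi_zM_z$ to $M_z^\circ$ have
$\Theta\le\gamma/4+4\m(c\cdot\one[P>\delta\gamma])$. Hence
$\|\sum_z\sigma_z(\chi_zM_z-M_z^\circ)\|_1\to0$, by \eqref{eq:l1} and
\eqref{eq:diffuse}.

\emph{3. The main term.} Define
\[
 W(x):=1+\frac1\gamma\sum_za_z^2P(z,x),\qquad
 p_z(x):=\frac{\one_z(x)P(z,x)}{\gamma\,W(x)},\qquad
 \tilde M_z:=W^{-1/2}M_z^\circ W^{-1/2}.
\]
By \eqref{eq:a}, $\E W\le1+8\bar\rho$. By \eqref{eq:form}, the hypotheses of
Lemma~\ref{lem:signs} in Appendix~\ref{app:signs} hold for $\tilde M_z$, $p_z$ and
$a_z\one[a_z\ge\gamma]$, with $L=1/\gamma$. To estimate the quantity $s$ of that
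lemma, note that
\[
 \tilde M_z(0,y)^2\le\tfrac\delta4\,a_z^2\,p_z(0)\,\gamma^2|(2G+\partial_zG)(0,y)|^2 ,
\]
and that $\gamma^2\sum_y|(2G+\partial_zG)(0,y)|^2\le8\gamma\rho(0)+2\gamma$ when
$p_z(0)\ne0$. Thus $s\le\delta\gamma(2\bar\rho+1)$.

The lemma gives $\sum_z\sigma_zM_z^\circ=W^{1/2}(X+X')W^{1/2}$, with
$N(W^{1/2}XW^{1/2})\le6\eps\,\E W$. The second part is estimated by \eqref{eq:l1},
with the weights $\vartheta_z\one[a_z\ge\gamma]$, for which
$\Theta\le s/(2\gamma)$. This gives $\|W^{1/2}X'W^{1/2}\|_1\le C\sqrt\delta$. Since
$\eps$ is arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:N}]
\emph{1. Comparison with a Markov chain.} Fix $\beta\in(0,\frac12]$ and $n$. For
$0\le j\le n$ let $c_j,\rho_j,P_j$ refer to the scale $(1-\beta)^j\gamma$. The
masses of the two sides of \eqref{eq:step} differ by $\beta^2\bar\rho$. With
Lemma~\ref{lem:noise} this gives
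\[
 N\big(c_{j+1}-(1-\beta)c_j-\beta\,c_j\rho_j^{-1}c_j\big)\le2\beta^2\bar\rho+o(1).
\]
Define polynomials by $\phi_0(x)=x$ and
$\phi_{j+1}=(1-\beta)\phi_j+\beta\phi_j^2$. The kernels $\Pi_j=\phi_j(P_0)$ are
stochastic. The kernels $k_j=\rho_0\Pi_j$ are symmetric and satisfy
$k_{j+1}=(1-\beta)k_j+\beta k_j\rho_0^{-1}k_j$, with $k_0=c_0$. We have the identity
\[
 c_j\rho_j^{-1}c_j-k_j\rho_0^{-1}k_j
 =(c_j-k_j)P_j+\Pi_j^T(c_j-k_j)+\Pi_j^T(\rho_0-\rho_j)P_j ,
\]
and $\E|\rho_0-\rho_j|\to0$ by Lemma~\ref{lem:diffuse}. So by \eqref{eq:Nprop},
$N(c_{j+1}-k_{j+1})\le(1+\beta)N(c_j-k_j)+2\beta^2\bar\rho+o(1)$, whence
\begin{equation}\label{eq:classical}
 \limsup_{\gamma\downarrow0}N(c_n-k_n)\le2\beta\bar\rho\,e^{n\beta}.
\end{equation}

\emph{2. A spectral gap with defects.} We drop the index $0$. The Dirichlet form
of the chain is
\[
 \mathcal E(f)=\tfrac12\sum_{x,y}c(x,y)\,|f(x)-f(y)|^2=\langle f,\rho(1-P)f\rangle .
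\]
For an edge $\{x,w\}$,
\[
 O(x,w)|f(x)-f(w)|^2\le2\sum_yc(x,y)|f(x)-f(y)|^2+2\sum_yc(w,y)|f(w)-f(y)|^2 .
\]
Let $n_\kappa(x)$ be the number of $w\sim x$ with $O(x,w)<\kappa$. Summing over the
edges and using \eqref{eq:poinc}, we get
$\Delta\|f\|^2\le4D\kappa^{-1}\mathcal E(f)+2\langle f,n_\kappa f\rangle$.
Therefore, for all real $f\in\ell^2(\G)$,
\begin{equation}\label{eq:gap}
 \langle f,\rho f\rangle\le L\,\mathcal E(f)+\langle f,\alpha f\rangle,\qquad
 L=\frac{4DK}{\kappa\Delta},\quad \alpha=\rho\,\one[\rho>K]+\frac{2K}\Delta n_\kappa .
\end{equation}
Given $\eps>0$, Lemma~\ref{lem:reg} allows us to choose first $K$ and then $\kappa$
so that $\E\alpha\le\eps$ for all $\gamma$.

\emph{3. Conclusion.} On $[-1,1]$ we have $\phi_{j+1}=\phi_j\,(1-\beta(1-\phi_j))$,
and by induction $1-\phi_j(x)\ge(1-x)/2$. Hence
$\phi_n(x)^2\le e^{-n\beta(1-x)}$ and $(1-x)\phi_n(x)^2\le1/(n\beta)$.

For finitely supported $g$ the function $\Pi_ng$ lies in $\ell^2(\G)$ almost
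surely, by mass transport. Apply \eqref{eq:gap} to it, and use the spectral theorem
for $P$ on $\ell^2(\G,\rho)$:
\[
 \langle\Pi_ng,\rho\,\Pi_ng\rangle\le\frac L{n\beta}\langle g,\rho g\rangle
 +\langle g,\tilde\alpha g\rangle,\qquad
 \tilde\alpha(y)=\sum_x\alpha(x)\Pi_n(x,y).
\]
Here $\E\tilde\alpha=\E\alpha\le\eps$. For every $t>0$,
$2|\langle f,k_ng\rangle|\le t\langle f,\rho f\rangle+t^{-1}\langle\Pi_ng,\rho\,\Pi_ng\rangle$.
Optimizing in $t$ and adding \eqref{eq:classical}, we obtain
\[
 \limsup_{\gamma\downarrow0}N(c_\gamma)\le2\beta\bar\rho\,e^{n\beta}
 +\Big(\frac{L\bar\rho^2}{n\beta}+\eps\bar\rho\Big)^{1/2}.
\]
Put $\beta=s/n$, and let $n\to\infty$, then $s\to\infty$, and then
$\eps\downarrow0$.
\end{proof}

\appendix

\section{Local estimates}\label{app:local}

\begin{proof}[Proof of the second inequality in \eqref{eq:poinc}]
Let $t(x)-\E t=\sum_{I\neq\emptyset}t_I(x)$ be the Hoeffding decomposition, and
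$f_I(x)=(\E\,t_I(x)^2)^{1/2}$. Two applications of mass transport give
\[
 \sum_{w\sim0}\Cov(t(0),t(w))\le\sum_If_I(0)\,(Af_I)(0)
 =\sum_{I\ni0}\frac{\langle f_I,Af_I\rangle}{|I|}
 \le\|A\|\sum_{I\ni0}\frac{\|f_I\|^2}{|I|}=\|A\|\Var t(0).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
We use \eqref{eq:schur} at $z=0$ and write $u=u_0$, $\Sigma=\Sigma_0$. All bounds
are uniform over the family. By \eqref{eq:apriori}, both $G(0,0)$ and $v-\Sigma$
are tight.

\emph{1. The variable $1/u(w)$ is tight.} Let $\tilde\PP$ be the law under which
the potentials on the set $\mathcal N$ of neighbors of $0$ are replaced by
independent Cauchy variables with center $E$ and a large width $M$. The function
$\log|u(w)|$ is bounded above and subharmonic in each value of the potential in the
lower half plane. Hence $\tilde\E\log|u(w)|\ge\E\log|u^*|$, where $u^*$ is computed
with the potential $E-iM$ on $\mathcal N$ and $U-i(\mu-\gamma)$ elsewhere. The
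Schur complement formula gives
\[
 u^*=\langle\delta_w,(B-iM)^{-1}\one_{\mathcal N}\rangle,\qquad
 \|B\|\le\gamma+D+D^2/\mu ,
\]
so $|u^*|\ge1/(2M)$ for a fixed large $M$. Since $\tilde\E\log_+|u(w)|\le C$ by
\eqref{eq:apriori}, $1/u(w)$ is tight under $\tilde\PP$. On the event that the
potential on $\mathcal N$ lies in $[-K,K]$ we have $d\PP/d\tilde\PP\le C_K$. So
$1/u(w)$ is also tight under $\PP$.

\emph{2. Neighboring rows overlap.} If $u(y)\neq0$, then by \eqref{eq:schur}
\[
 \frac{G(w,y)}{G(0,y)}=u(w)+\theta_y(v-\Sigma),\qquad
 \theta_y=\frac{G^{(0)}(w,y)}{u(y)} .
\]
Suppose that $|u(w)|\ge1/K$ and $|v-\Sigma|\le K$, and that the ratio has modulus
less than $\kappa\le1/(2K)$. Then $|\theta_y|\ge1/(2K^2)$, and $v$ lies in an
interval of length $4K^2\kappa$ determined by the other variables. Since
$P(0,\cdot)$ does not depend on $v$,
\[
 \E\sum_yP(0,y)\,\one\big[|G(w,y)|<\kappa|G(0,y)|\big]
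 \le\PP\big(|u(w)|<\tfrac1K\big)+\PP(|v-\Sigma|>K)+CK^2\kappa .
\]
When the sum on the left is at most $\frac12$, we have
$O(0,w)\ge\frac12\kappa^2\rho(0)$. Hence $\rho(0)/O(0,w)$ is tight. So are
$\rho(0)/\rho(w)$ and, by transitivity, $\rho(w)/\rho(0)$.

\emph{3. A zero-one law.} Let $\rho^*$ be a limit in distribution of the fields
$\rho$ along a sequence in the family. By Step 2 the events $\{\rho^*(0)>0\}$ and
$\{\rho^*(w)>0\}$ agree almost surely. Apply \eqref{eq:poinc} to
$t=\min\{\rho/\eps,1\}$, pass to the limit, and let $\eps\downarrow0$. This shows
that $\PP(\rho^*(0)>0)$ is $0$ or $1$, and it is $1$ because the family is
metallic. Thus $1/\rho(0)$ is tight, and by Step 2 so is $1/O(0,w)$.

Finally, $1/\Im\Sigma=|G(0,0)|^2/\rho(0)$ is tight, and $|G(0,0)|>K$ implies
$\Im\Sigma<1/K$. Integration over $v$ gives
$\E[\rho(0);|G(0,0)|>K]\le2\mu^{-1}\PP(\Im\Sigma<1/K)$, which tends to zero as
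$K\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:min}]
Multiply the equation for $G(y,0)$ by $|y|\,\overline{G(y,0)}$, sum over $y$, and
take the imaginary part. This gives
\[
 \sum_y|y|\,c(0,y)\le\sum_{\{y,w\}\text{ edge}}
 \big|\Im\big[\overline{G(y,0)}\,G(w,0)\big]\big| .
\]
By mass transport,
$\gamma\m(c\cdot d)\le\frac12\sum_{w\sim0}\E\,\gamma\sum_x|\Im[\overline{G(0,x)}G(w,x)]|$.
The summand does not change if a real multiple of $G(0,\cdot)$ is subtracted from
$G(w,\cdot)$. The Gram matrix of the vectors $\sqrt\gamma\,G(0,\cdot)$ and
$\sqrt\gamma\,G(w,\cdot)$ is the real matrix
$\Gamma_w=(\Im G(x,y))_{x,y\in\{0,w\}}$. The Cauchy--Schwarz inequality therefore
yields
\[
 \gamma\m(c\cdot d)\le\tfrac12\sum_{w\sim0}\E\sqrt{\det\Gamma_w} .
\]
(A closely related two-site quantity serves as a criterion for $ac$ spectrum in
\cite{JLW}.) Minami's estimate \cite{Mi,GV} states that
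$\E\det\Gamma_w\le\pi^2\|\varrho\|_\infty^2$, with $\varrho$ the single-site
density. Here this is at most $4/\mu^2$. Since $\det\Gamma_w\le a^2$ unless
$\rho(0)>a$ or $\rho(w)>a$, the claim follows from Cauchy--Schwarz.
\end{proof}

\section{A bound for sums with random signs}\label{app:signs}

The norm of a random sum of matrices generally grows with the dimension, because
of rare regions. The next lemma removes these regions by stopping a small fraction
of the summands. Its proof adapts the barrier method \cite{BSS}, in the random walk
form used in \cite{RR}, to covariant operators. By mass transport,
$\tau(X):=\E X(0,0)$ is a trace on the bounded covariant operators. In this
appendix, inequalities between operators are meant as quadratic forms.

\begin{lemma}\label{lem:signs}
Let $0<\eps\le1$ and $\delta=\eps^6/2000$. Let numbers $a_z\ge0$, multiplication
operators $p_z\ge0$ and real symmetric operators $M_z$ be jointly covariant, with
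\[
 \pm M_z\le a_zp_z,\qquad p_z\le\delta,\qquad \sum_za_z^2p_z\le1,\qquad
 \sum_za_zp_z\le L
\]
for some constant $L$. Put $s=\E\sum_{z,y}M_z(0,y)^2$, and let $\sigma_z$ be fair
signs, independent of each other and of these data. Then there is a covariant
decomposition $\sum_z\sigma_zM_z=X+X'$ with
\[
 \|X\|\le6\eps,\qquad \E_\sigma\,X'(x,y)^2\le4\sum_z\vartheta_zM_z(x,y)^2 ,
\]
where the field $\vartheta_z\in[0,1]$ depends only on the data and
$\E[a_0^2\vartheta_0]\le2s$.
\end{lemma}

\begin{proof}
We may assume $s>0$. For $T>1/\eps$ choose a function $g$ such that $1/g$ is
smooth, nonincreasing and $1$-Lipschitz, equals $\eps$ on $(-\infty,-2\eps]$, and
equals $1/T$ on $[0,\infty)$. Put $g_+=g-1/\eps\ge0$ and
$f(x)=\int_{-\infty}^xg_+^2$. Then
\begin{equation}\label{eq:divided}
 \frac{f'(x)-f'(y)}{x-y}\le g(x)g(y)\big(g_+(x)+g_+(y)\big),\qquad
 gg_+\le2f'+\eps^{-2},\qquad g\le f'+2/\eps .
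\end{equation}

Let $n$ be odd and let $\sigma_{z,j}$ be independent fair signs. Define $X_0=0$ and
\[
 X_{j+1}=X_j+n^{-1/2}J_j,\qquad J_j=\sum_{z\text{ active}}\sigma_{z,j}M_z,\qquad
 Y_j^\pm=\pm X_j-(2+j/n)\eps ,
\]
where $z$ is \emph{active} at step $j$ if
$\|p_z^{1/2}g(Y_j^\pm)p_z^{1/2}\|\le\eps/8$ for both signs. Note that
$\|J_j\|\le L$.

\emph{The potential function.} Fix a sign, and abbreviate $f'=f'(Y_j^\pm)$ and
$g=g(Y_j^\pm)$. Since $f''$ is smooth with compact support, the third derivative of
$t\mapsto\tau f(Y+tJ)$ is at most $C_f\|J\|^3$, uniformly in $Y$. The second
derivative at $t=0$ is the integral of the quotient in \eqref{eq:divided} against
the positive symmetric measure $\tau(\one_{dx}(Y)J\one_{dy}(Y)J)$. The term linear
in $J_j$ has mean zero. Hence
\[
 n\big(\tau f(Y^\pm_{j+1})-\tau f(Y^\pm_j)\big)\le-\eps\,\tau(f')
 +\tau\big((2f'+\eps^{-2})J_jgJ_j\big)+O(n^{-1/2}).
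\]
Write $M_z=a_zp_z^{1/2}K_zp_z^{1/2}$ with $\|K_z\|\le1$. The average of $J_jgJ_j$
over the signs $\sigma_{z,j}$ is
\[
 \sum_{z\text{ active}}M_zgM_z\le\frac\eps8\sum_za_z^2p_z\le\frac\eps8 .
\]
Similarly $\Xi:=\sum_zM_z^2\le\delta$, and $\tau(\Xi)=s$. Therefore
$\tau(J_jgJ_j)\le\tau(g\,\Xi)\le\delta\,\tau(f')+2s/\eps$. The increment above is
thus at most $-\frac\eps2\tau(f')+2s\eps^{-3}+O(n^{-1/2})$. As $f(Y_0^\pm)=0$, for
$n$ large enough in terms of $T$,
\begin{equation}\label{eq:barrier}
 \tau f(Y_n^\pm)+\frac\eps{2n}\sum_{j<n}\tau f'(Y_j^\pm)\le3s\eps^{-3}.
\end{equation}

\emph{Inactive sites are rare.} If $z$ is inactive at step $j$, then for one of the
signs $\|p_z^{1/2}g_+p_z^{1/2}\|\ge\eps/8-\delta/\eps\ge\eps/16$. By mass transport,
\[
 \E\big[a_0^2\,\|p_0^{1/2}g_+p_0^{1/2}\|_{\rm HS}^2\big]
 =\E\sum_yg_+(0,y)^2\sum_za_z^2\,p_z(0)p_z(y)\le\delta\,\tau(f').
\]
Let $\vartheta_z^T$ be the expected fraction of steps at which $z$ is inactive,
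given the data. By \eqref{eq:barrier},
\[
 \E[a_0^2\vartheta^T_0]\le2\cdot256\,\eps^{-2}\delta\cdot6s\eps^{-4}\le2s .
\]

\emph{Passage to the limit.} Let $w_z=n^{-1/2}\sum_j\sigma_{z,j}$. By orthogonality
of martingale increments, the $(x,y)$ entry of $\sum_zw_zM_z-X_n$ has second moment
$\sum_z\vartheta_z^TM_z(x,y)^2$, given the data. Let $\hat X_T$ be obtained from
$X_n$ by clipping its spectrum to $[-3\eps,3\eps]$. Since
$f(x)\ge(T-1/\eps)^2x_+$, \eqref{eq:barrier} gives
\[
 \E|(X_n-\hat X_T)(x,y)|\le\tau|X_n-\hat X_T|\longrightarrow0\qquad(T\to\infty).
\]
Realize the signs of the lemma as $\sigma_z=\operatorname{sign}w_z$, and condition
on them and on the data. Then $w_z$ becomes $\sigma_z\,\E|w_z|$, and
$\E|w_z|\to\sqrt{2/\pi}$ as $n\to\infty$. Along a subsequence $T,n\to\infty$, the
conditioned entries of $\hat X_T$ and the variables $\vartheta_z^T$ converge
weak-$*$ in $L^\infty$ to covariant limits $\hat X$ and $\vartheta_z$, with
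$\|\hat X\|\le3\eps$. Put $X=\sqrt{\pi/2}\,\hat X$. The bound on $X'$ follows from
Jensen's inequality and the weak lower semicontinuity of second moments.
\end{proof}

\section{Examples with a nonempty metallic phase}\label{app:ex}

Step 2 in the proof of Theorem~\ref{thm:main} shows that \eqref{eq:crit}, for any
admissible $k$, $r$ and $\gamma_0<\mu/2$, implies $(E,\mu)\in\M$. We check it for
Lloyd's model on graphs with $\|A\|\le3\sqrt D$ and $D$ large. The Cartesian square
of a regular tree of large degree is such a graph.

Take $E=0$, $\mu=\|A\|\ge\sqrt D$ and $\gamma_0=\mu/4$. Then
$1/(2\mu)\le\bar\rho\le1/\mu$. Choose
\[
 r=\rho+2\bar\rho,\qquad r^{1/2}k\,r^{1/2}=c+\bar\rho\,(\nu+A/\mu),
\]
so that $\|k\|\le1$, $\E r\le3/\mu$, and every term of $S(\gamma_0)$ is
nonpositive. From $\E G=(-A-i\mu)^{-1}$ and the Ward identity,
\[
 \frac1D\sum_{y\sim0}\E|G(0,y)|\ge\frac1D\Big\langle\delta_0,\frac{A^2}{A^2+\mu^2}\delta_0\Big\rangle
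 \ge\frac1{2\mu^2},\qquad
 \frac1D\sum_{y\sim0}\E|G(0,y)|^2\le\frac{36}{\mu^4}.
\]
So there is a universal $a>0$ such that, for a uniformly chosen neighbor $y$, one
has $a\le\mu^3c(0,y)\le1/a$ with probability at least $a$. On the edges
$\hat c_{\gamma_0}\ge1/(2\mu^2)$. For large $D$ this gives
\[
 S(\gamma_0)\le-a^2D\mu^{-3}\log(a\mu/2)<-37/\mu ,
\]
which implies \eqref{eq:crit}. On the other hand there is localization at large
$|E|$ \cite{AM}. For $\lambda=\|A\|$ the set $\M_\lambda$ is thus a nonempty bounded
open set, and all parts of Theorem~\ref{thm:main} have content.

\begin{thebibliography}{99}
\small

\bibitem{AL} A.~Aggarwal and P.~Lopatto, Mobility edge for the Anderson model on
the Bethe lattice, arXiv:2503.08949.

\bibitem{AM} M.~Aizenman and S.~Molchanov, Localization at large disorder and at
extreme energies: an elementary derivation, Commun. Math. Phys. \textbf{157}, 245
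(1993).

\bibitem{AW12} M.~Aizenman and S.~Warzel, Absolutely continuous spectrum implies
ballistic transport for quantum particles in a random potential on tree graphs,
J. Math. Phys. \textbf{53}, 095205 (2012).

\bibitem{AW13} M.~Aizenman and S.~Warzel, Resonant delocalization for random
Schr\"odinger operators on tree graphs, J. Eur. Math. Soc. \textbf{15}, 1167 (2013).

\bibitem{BSS} J.~Batson, D.~A.~Spielman and N.~Srivastava, Twice-Ramanujan
sparsifiers, SIAM J. Comput. \textbf{41}, 1704 (2012).

\bibitem{BO} S.~Becker and I.~Oltman, Disorder on the hyperbolic square lattice I:
Anderson delocalization and absolutely continuous spectrum, arXiv:2609.20798.

\bibitem{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm, Critical
percolation on any nonamenable group has no infinite clusters, Ann. Probab.
\textbf{27}, 1347 (1999).

\bibitem{BLS} I.~Benjamini, R.~Lyons and O.~Schramm, Percolation perturbations in
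potential theory and random walks, in \emph{Random Walks and Discrete Potential
Theory} (Cambridge Univ. Press, 1999), p.~56.

\bibitem{BS} A.~Boutet de Monvel and M.~Sabri, Ballistic transport in periodic and
random media, arXiv:2202.00940.

\bibitem{GV} G.~M.~Graf and A.~Vaghi, A remark on the estimate of a determinant by
Minami, Lett. Math. Phys. \textbf{79}, 17 (2007).

\bibitem{Gu} I.~Guarneri, On an estimate concerning quantum diffusion in the
presence of a fractal spectrum, Europhys. Lett. \textbf{21}, 729 (1993).

\bibitem{IHV} P.~Ivanisvili, R.~van Handel and A.~Volberg, Rademacher type and
Enflo type coincide, Ann. of Math. \textbf{192}, 665 (2020).

\bibitem{JLW} V.~Jak\v si\'c, Y.~Last and S.~Warzel, A note on extended states on
the Bethe lattice, arXiv:2609.06987.

\bibitem{Kl} A.~Klein, Spreading of wave packets in the Anderson model on the Bethe
lattice, Commun. Math. Phys. \textbf{177}, 755 (1996).

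\bibitem{KS} A.~Klein and C.~Sadel, Ballistic behavior for random Schr\"odinger
operators on the Bethe strip, J. Spectr. Theory \textbf{1}, 409 (2011).

\bibitem{Ll} P.~Lloyd, Exactly solvable model of electronic states in a
three-dimensional disordered Hamiltonian: non-existence of localized states,
J. Phys. C \textbf{2}, 1717 (1969).

\bibitem{LN} R.~Lyons and F.~Nazarov, Perfect matchings as IID factors on
non-amenable groups, European J. Combin. \textbf{32}, 1115 (2011).

\bibitem{LP} R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks}
(Cambridge Univ. Press, 2016).

\bibitem{Mi} N.~Minami, Local fluctuation of the spectrum of a multidimensional
Anderson tight binding model, Commun. Math. Phys. \textbf{177}, 709 (1996).

\bibitem{OA3} OpenAI, Absolutely continuous spectrum for weak-disorder Anderson
models in dimensions at least three, preprint (2026), github.com/openai/math.

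\bibitem{OA2} OpenAI, Pure-point spectrum for the two-dimensional Anderson model at
every positive disorder, preprint (2026), github.com/openai/math.

\bibitem{RR} V.~Reis and T.~Rothvoss, Linear size sparsifier and the geometry of
the operator norm ball, arXiv:1907.02145.

\bibitem{Sa} C.~Sabot, On a strange similarity between the $H^{2|2}$-model and the
Anderson model with Cauchy potential, arXiv:2611.27863.

\bibitem{Ya} H.-T.~Yau, Relative entropy and hydrodynamics of Ginzburg--Landau
models, Lett. Math. Phys. \textbf{22}, 63 (1991).

\end{thebibliography}

\end{document}
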